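\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H^2}
\newcommand{\E}{\mathbb E}
\newcommand{\MM}{\mathcal M}
\newcommand{\CAT}{\operatorname{CAT}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ori}{\operatorname{or}}

\title[Random planes and almost closed surfaces]{Invariant random planes and almost closed surfaces for CAT(-1) spaces and other hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

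\begin{document}

\begin{abstract}
We prove that a hyperbolic group with non-zero second cohomology in some unitary representation contains quasiconvex surfaces whose boundary length is an arbitrarily small fraction of their Euler characteristic. Such a group also contains closed surface groups in a measurable sense. Both results come from a $\PSL_2(\R)$-invariant probability measure on proper Lipschitz maps of the hyperbolic plane, which we construct by solving an extremal problem in bounded cohomology. The hypothesis holds for compact locally $\CAT(-1)$ spaces with positive second Betti number, and for closed negatively curved manifolds of dimension two to five, with no pinching assumption. With coefficients in spaces of continuous functions, the cohomological condition is both necessary and sufficient. These are approximate and measurable answers to Gromov's surface subgroup question; we do not obtain closed surfaces.
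\end{abstract}

\maketitle

\section{Introduction}

The geodesic flow of a compact locally $\CAT(-1)$ space $X$ is the action of $\R$ on the parametrized lines in $X$. It has many invariant measures and periodic orbits, and both are described by the symbolic dynamics of Constantine, Lafont and Thompson \cite{CLT}. This paper concerns the corresponding objects one dimension higher. An \emph{invariant random plane} in $X$ is a probability measure on maps $\HH\to X$ with a common Lipschitz constant, which is invariant under precomposition by $G=\PSL_2(\R)$. We call it \emph{proper} if almost every map lifts to a proper map into the universal cover. There is a version of this notion for any hyperbolic group, see Definition \ref{d.plane}. A $\pi_1$-injective closed surface of genus at least two carries a proper invariant random plane, and plays the part of a periodic orbit. In contrast with dimension one, there is no evident reason for either object to exist.

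Our motivation is Gromov's question of whether every one-ended hyperbolic group contains a closed surface group. Positive answers are known for closed hyperbolic $3$-manifolds by Kahn and Markovic \cite{KM}, for the other cocompact rank one lattices \cite{Ham, KLM, KR}, for random groups \cite{CW}, and for graphs of free groups with cyclic edge groups \cite{Cal, Wil}. The arguments for lattices begin with a proper invariant random plane, namely Haar measure on a family of totally geodesic planes, and then close it up. In variable curvature even this starting point is missing. Bonk and Kleiner \cite{BK} found a quasi-isometrically embedded plane in every one-ended hyperbolic group, but $G$ is not amenable, so one cannot average their plane to get an invariant measure. We determine exactly when a proper invariant random plane exists, and we show that it can always be closed up apart from an arbitrarily small proportion of boundary.

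For an element $\gamma$ of a hyperbolic group $\Gamma$, let $\ell(\gamma)=\lim|\gamma^n|/n$ be its stable word length. Given a compact surface $S$ and a homomorphism $\pi_1S\to\Gamma$, let $\ell(\partial S)$ be the sum of the stable lengths of the images of the boundary components. We say that $\Gamma$ \emph{contains almost closed surfaces} if for every $\epsilon>0$ there is a compact connected oriented surface $S$, with $\partial S\neq\emptyset$ and $\chi(S)<0$, and an injective homomorphism $\pi_1S\to\Gamma$ such that
\[ \ell(\partial S)\le\epsilon\,|\chi(S)|. \]
We add the word \emph{quasiconvex} if the homomorphisms can be taken to be quasi-isometric embeddings. A group with a closed hyperbolic surface subgroup contains almost closed surfaces, as one sees by cutting large cyclic covers along a single curve. Weak forms of the surface subgroup conjecture in this spirit were considered for hyperbolic $3$-manifolds by Bowen \cite{Bo1}.

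\begin{thmx}\label{t.equiv}
For a non-elementary hyperbolic group $\Gamma$, the following are equivalent:
\begin{enumerate}
\item $H^2(\Gamma;C(K))\neq0$ for some action of $\Gamma$ on a compact Hausdorff space $K$;
\item $\Gamma$ has a proper invariant random plane;
\item $\Gamma$ contains almost closed quasiconvex surfaces;
\item $\Gamma$ contains almost closed surfaces.
\end{enumerate}
\end{thmx}

In particular, all four conditions fail for virtually free groups, and (1) is a necessary condition for the existence of a surface subgroup. Taking $K$ to be a point, we see that they hold whenever $H^2(\Gamma;\R)\ne0$. Our main result gives a much more flexible sufficient condition.

\begin{thmx}\label{t.main}
Let $\Gamma$ be a hyperbolic group such that $H^2(\Gamma;\mathcal H)\neq0$ for some unitary representation $\mathcal H$. Then $\Gamma$ has a proper invariant random plane and contains almost closed quasiconvex surfaces.
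\end{thmx}

The hypothesis can be checked using $\ell^2$-cohomology and index theory, even when ordinary cohomology gives nothing. We obtain the following application.

\begin{thmx}\label{t.cat}
Let $X$ be a compact, connected, locally $\CAT(-1)$ space which is not simply connected. Suppose that one of the following holds:
\begin{enumerate}
\item some finite cover of $X$ has positive second Betti number;
\item $X$ is a finite $2$-complex with $\chi(X)>0$;
\item $X$ is homeomorphic to a closed smooth manifold of dimension $2$, $3$, $4$ or $5$.
\end{enumerate}
Then $X$ carries a proper invariant random plane. For every $\epsilon>0$, there is a $\pi_1$-injective map into $X$ from a compact surface $S$ with $\chi(S)<0$, such that $\pi_1S$ is convex cocompact and the boundary maps to closed geodesics of total length at most $\epsilon|\chi(S)|$.
\end{thmx}

Case (1) includes all closed negatively curved K\"ahler manifolds. Case (2) includes all such $2$-complexes with finite first homology, and hence those whose fundamental group has property (T). For manifolds, the conclusion in dimension three also follows from \cite{KM} and geometrization. We know of no earlier result of this kind which covers all negatively curved manifolds of dimension four or five.

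Restricting a random plane to an orbit of a Fuchsian group gives a measurable answer to Gromov's question, comparable to the measurable answer to von Neumann's problem given by Gaboriau and Lyons \cite{GL}.

\begin{corx}\label{c.meas}
Suppose that $\Gamma$ satisfies the conditions of Theorem \ref{t.equiv}, and let $\Pi$ be the fundamental group of a closed oriented surface of genus at least two. There is a probability measure on the maps $f:\Pi\to\Gamma$ with $f(1)=1$, invariant under $f\mapsto f(g)^{-1}f(g\,\cdot\,)$ for all $g\in\Pi$, such that almost every $f$ is finite-to-one and Lipschitz with a uniform constant.
\end{corx}

These measures are randomorphisms in the sense of Monod \cite{Mon}, and the point masses among them are exactly the injective homomorphisms. We stress that Gromov's question itself is not settled here. We do not remove the last portion of the boundary, and our quasiconvexity constants depend on $\epsilon$. We also do not know whether every one-ended hyperbolic group satisfies condition (1) of Theorem \ref{t.equiv}.

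The starting point of the proof is the principle, used by Calegari \cite{Cal}, that a surface realizing the Gromov norm of a homology class is $\pi_1$-injective. Such surfaces are not known to exist in general. We show that an extremal \emph{random} plane always exists, using Mineyev's theorem \cite{Min}, strong hyperbolicity \cite{NS} and Penner's lambda lengths \cite{Pen}. Random ideal triangulations were used earlier, for the Ehrenpreis problem, in \cite{KM2}. The proof that an extremal plane is proper is a counterpart of the faithfulness of maximal representations \cite{BIW}; see \cite{Sav} for maximal measurable cocycles. The passage to compact surfaces combines a counting estimate with Bowen's periodic approximation for free groups \cite{Bo2}.

We collect background in \S\ref{s.prelim}. The extremal plane is constructed in \S\ref{s.max} and shown to be proper in \S\ref{s.proper}. Almost closed surfaces are treated in \S\ref{s.surfaces}, which finishes the proof of Theorem \ref{t.equiv}. Theorems \ref{t.main} and \ref{t.cat} and Corollary \ref{c.meas} are proved in \S\ref{s.applications}.

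\section{Preliminaries}\label{s.prelim}

\subsection{Hyperbolic groups}

Throughout, $\Gamma$ is a non-elementary hyperbolic group with a fixed word length $|\cdot|$. Elementary groups have vanishing second cohomology with coefficients in any real vector space, so this is no restriction in Theorem \ref{t.main}. We write $d$ for the distance in $\HH$, and fix a basepoint $o\in\HH$. The signed area of a geodesic triangle is denoted by $\Area(x,y,z)$.

The \emph{Rips complex} $P_r$ is the set of probability measures on $\Gamma$ whose support has diameter at most $r$. We give it the $\ell^1$ metric. We fix $r_0\geq1$ so that $P=P_{r_0}$ is contractible. We use the local-to-global principle: for each $Q$ there are $R$ and $Q'$ such that a path in $\Gamma$ whose subpaths of length $R$ are $(Q,Q)$-quasi-geodesics is a $(Q',Q')$-quasi-geodesic. See \cite[Chapters 3 and 5]{CDP} for these facts.

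\begin{thm}[\cite{NS}, see also \cite{BHM}]\label{t.strong}
There is a left-invariant metric $d_\Gamma$ on $\Gamma$, quasi-isometric to the word metric, with the following properties.
\begin{enumerate}
\item The function $\lambda_\Gamma=e^{d_\Gamma/2}$ satisfies
\[ \lambda_\Gamma(a,b)\lambda_\Gamma(p,q)\le\lambda_\Gamma(a,p)\lambda_\Gamma(b,q)+\lambda_\Gamma(a,q)\lambda_\Gamma(b,p). \]
\item There is $C_0$ such that for each $g\in\Gamma$ and $t\in[0,d_\Gamma(1,g)]$, some $\sigma(g,t)\in\Gamma$ satisfies $d_\Gamma(1,\sigma(g,t))\le t+C_0$ and $d_\Gamma(\sigma(g,t),g)\le d_\Gamma(1,g)-t+C_0$.
\end{enumerate}
\end{thm}

Property (1) is called strong hyperbolicity. In general one takes a small multiple of a Green metric. For a free cocompact action on a $\CAT(-1)$ space, the metric on an orbit will do. We fix a choice of $\sigma$ which is measurable in $t$.

\subsection{Cohomology}

Let $V$ be a real Banach space with an isometric action of $\Gamma$. A \emph{$k$-cochain} is an equivariant alternating map $\Gamma^{k+1}\to V$, and a \emph{$k$-chain} is such a map supported on finitely many orbits. Cochains carry the usual coboundary $\delta$ and the supremum norm, which may be infinite. For a chain $z$, and a cochain $c$ with values in a space paired with $V$, we set
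\begin{gather*}
\partial z(a_1,\dots,a_k)=\sum_{a}z(a,a_1,\dots,a_k),\qquad
\|z\|=\frac1{(k+1)!}\sum\|z(1,a_1,\dots,a_k)\|,\\
\langle c,z\rangle=\frac1{(k+1)!}\sum\langle c(1,a_1,\dots,a_k),z(1,a_1,\dots,a_k)\rangle.
\end{gather*}
Then $\langle\delta c,z\rangle=\langle c,\partial z\rangle$, and the dual of the space of $k$-chains is the space of bounded $k$-cochains with values in $V^*$.

We write $C^k(P;V)$ for the cochains defined only on the ordered simplices of $P$, and $C_k(P;V)$ for the chains supported on these simplices. There are finitely many orbits of simplices, so $C^k(P;V)$ is a Banach space with dual $C_k(P;V^*)$. Restriction to $P$ induces an isomorphism on cohomology, and both complexes compute $H^*(\Gamma;V)$.

\begin{thm}[Mineyev \cite{Min}]\label{t.mineyev}
Every class in $H^2(\Gamma;V)$ is represented by a bounded cocycle $\Gamma^3\to V$.
\end{thm}

Below, $K$ always denotes a compact Hausdorff $\Gamma$-space, $C(K)$ is its space of real continuous functions, and $M(K)=C(K)^*$. By Gelfand's theorem, the modules $\ell^\infty(\Gamma/H)$ and $L^\infty(Y)$, for $H$ a subgroup and $Y$ a probability measure preserving action, have the form $C(K)$. The next lemma is an ultraproduct argument of the type used in \cite{BS}.

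\begin{lem}\label{l.alt}
If $H^2(\Gamma;C(K))\ne0$ for some $K$, then \emph{(a)} below holds. Otherwise \emph{(b)} holds.
\begin{enumerate}
\item[(a)] For some $K$, there are a cocycle $c\in C^2(P;C(K))$ and a cycle $z\in C_2(P;M(K))$ with $\langle c,z\rangle\ne0$.
\item[(b)] There is $C\ge1$ such that for every $K$ and every $c\in C^2(P;C(K))$ with $\|c\|\le1$ and $\|\delta c\|\le1/C$, there is $\eta\in C^1(P;C(K))$ with $\|\eta\|\le C$ and $\|c-\delta\eta\|\le1/2$.
\end{enumerate}
Under \emph{(b)}, every cocycle $c\in C^2(P;C(K))$ has a primitive of norm at most $2C\|c\|$.
\end{lem}

\begin{proof}
The last statement follows by iterating (b) and summing a geometric series. Thus (b) implies that all the groups $H^2(\Gamma;C(K))$ vanish, while (a) implies that one of them does not. It remains to show that (a) holds if (b) fails.

For each $n$, let $c_n\in C^2(P;C(K_n))$ violate (b) with $C=n$. The algebra of bounded sequences in $\prod C(K_n)$, modulo sequences tending to zero, has the form $C(K)$. The sequence $(c_n)$ defines a cocycle $c\in C^2(P;C(K))$. Any $\eta\in C^1(P;C(K))$ lifts to a bounded sequence of cochains $\eta_n$, by averaging over the finite stabilizers of edges. Since $\|c_n-\delta\eta_n\|>1/2$ for large $n$, we have $\|c-\delta\eta\|\geq1/2$. The Hahn--Banach theorem gives a chain $z$ which annihilates the coboundaries but not $c$.
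\end{proof}

\subsection{Planes}

Let $\MM=\MM(r,L)$ be the space of $L$-Lipschitz maps $F:\HH\to P_r$, with the topology of locally uniform convergence. We write $F_a(x)$ for the mass that $F(x)$ gives to $a\in\Gamma$. Let $d_F(x,y)$ be the diameter of $\supp F(x)\cup\supp F(y)$ in the word metric. It satisfies the triangle inequality. If $d(x,y)\le1/L$ then the two supports meet, so
\begin{equation}\label{e.coarse}
d_F(x,y)\le A(d(x,y)+1),\qquad\text{where }A=r\max\{L,2\}.
\end{equation}
The group $\Gamma$ acts properly on $\MM$, and the quotient is compact by the Arzel\`a--Ascoli theorem. The group $G$ acts by $gF=F\circ g^{-1}$, and the two actions commute.

\begin{defn}\label{d.plane}
An \emph{invariant random plane} for $\Gamma$ is a $G$-invariant probability measure on $\Gamma\backslash\MM(r,L)$, for some $r$ and $L$. It is \emph{proper} if almost every $F$ is a proper map.
\end{defn}

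We write $\mathbb P$ and $\E$ for the probability and expectation of $\Gamma$-invariant events and functions.

\section{Maximal random planes}\label{s.max}

Let $\Omega$ be the compact metrizable space of all alternating cocycles $\omega:\Gamma^3\to[-1,1]$, with no invariance required. The group $\Gamma$ acts on $\Omega$ by translation. We extend each $\omega$ multilinearly to triples of probability measures on $\Gamma$. In this section, we prove the following.

\begin{prop}\label{p.max}
Suppose that $H^2(\Gamma;C(K))\ne0$ for some $K$. Then for some $r$ and $L$, there is a $G$-invariant probability measure on $\Gamma\backslash(\MM\times\Omega)$ such that
\begin{equation}\label{e.max}
\E\,\omega(F(x),F(y),F(z))=\tfrac1\pi\Area(x,y,z)\qquad\text{for all }x,y,z\in\HH.
\end{equation}
\end{prop}

Since $|\omega|\le1$, the constant $1/\pi$ is the largest possible, and we call such a measure \emph{maximal}.

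\subsection{Balanced laws on triangles}

\begin{defn}
A \emph{balanced law} is a probability measure $m$ on the space $\Gamma\backslash(\Gamma^3\times\Omega)$ of classes of tuples $(a,b,c,\omega)$, such that:
\begin{enumerate}
\item the diameter of $\{a,b,c\}$ is essentially bounded;
\item $m$ is invariant under cyclic permutation of $a,b,c$;
\item the classes of $(a,b,\omega)$ and $(b,a,\omega)$ have the same distribution.
\end{enumerate}
Its \emph{efficiency} is $\tau(m)=\int\omega(a,b,c)\,dm$.
\end{defn}

\begin{lem}\label{l.balanced}
Under the hypothesis of Proposition \ref{p.max}, there are balanced laws with efficiency arbitrarily close to $1$.
\end{lem}

\begin{proof}
Take $c$ and $z$ from Lemma \ref{l.alt}(a). By Theorem \ref{t.mineyev}, we may assume that $c$ is the restriction of a bounded cocycle on $\Gamma^3$. Choose a quasi-invariant probability measure $\nu$ on $K$ with respect to which the countably many values of $z$ are absolutely continuous. Let $V\subset M(K)$ be the space of all signed measures absolutely continuous with respect to $\nu$. Then $V^*=L^\infty(K,\nu)$.

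Let $N$ be the infimum of $\|z'\|$ over the $V$-valued cycles $z'$ on $\Gamma^3$ which are homologous to $z$. We have $N\ge|\langle c,z\rangle|/\|c\|>0$. By the Hahn--Banach theorem, there is a cocycle $\omega$ with values in $L^\infty(K,\nu)$ such that $\|\omega\|\le1$ and $\langle\omega,z\rangle=N$. Since $\Gamma$ is countable, we can regard it as an equivariant measurable map $k\mapsto\omega_k$ from a conull subset of $K$ to $\Omega$.

Choose $z'$ homologous to $z$ with $\|z'\|\le N/(1-\epsilon)$. On the slice $\{(a,b,c)\}\times\Omega$, place the image of the positive part $z'(a,b,c)^+$ under $k\mapsto\omega_k$. This defines a $\Gamma$-invariant measure on $\Gamma^3\times\Omega$, and hence a measure $m'$ on the quotient, which satisfies (1) and (2). Since $z'(a,b,c)^-=z'(b,a,c)^+$, the equation $\partial z'=0$ says that
\[ \sum_cz'(a,b,c)^+=\sum_cz'(b,a,c)^+, \]
which is (3). The total mass of $m'$ is $3\|z'\|$, and $\int\omega(a,b,c)\,dm'=3\langle\omega,z'\rangle=3N$. After normalization, $m'$ has efficiency at least $1-\epsilon$.
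\end{proof}

\subsection{Planes from labelled triangulations}\label{ss.labels}

Let $\mathcal T$ be the Farey triangulation, regarded as an oriented simplicial complex. A \emph{labelling} assigns $u_v\in\Gamma$ to each vertex $v$ of $\mathcal T$, so that adjacent labels are a bounded distance apart. We associate a plane to each labelling. The important point is that its Lipschitz constant does not depend on the bound.

A decorated ideal triangle is an ideal triangle with a horoball at each vertex. It is determined up to isometry by the three signed distances between the horoballs, and these can be arbitrary \cite[\S2]{Pen}. Realize each triangle of $\mathcal T$ in this way, with distance $d_\Gamma(u_v,u_w)$ along the edge $vw$. Glue the triangles so that the horoballs match, and call the resulting surface $H_u$.

The horocyclic arc at the vertex $v$ of the triangle $vww'$ has length
\[ \lambda_\Gamma(u_w,u_{w'})\big/\lambda_\Gamma(u_v,u_w)\lambda_\Gamma(u_v,u_{w'}). \]
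This is at most $1$, so no horoball reaches the opposite side. Only finitely many decorated triangles occur. A path of finite length goes a bounded depth into the horoballs, so each passage between two different sides of a triangle costs it a definite length. It therefore stays in finitely many triangles. Thus $H_u$ is complete, and so it is isometric to $\HH$.

Let $b_v$ be the Busemann function on $H_u$ which vanishes on the horocycle at $v$ and is negative inside it. For distinct vertices $v,w$, let $D(v,w)=\min(b_v+b_w)$ be the signed distance between their horoballs.

\begin{lem}\label{l.ptolemy}
For all distinct vertices $v,w$, we have $d_\Gamma(u_v,u_w)\le D(v,w)$.
\end{lem}

\begin{proof}
We use induction on the number of edges crossed by the geodesic from $v$ to $w$. If it crosses none, then equality holds. Otherwise, let $pq$ be the last edge crossed, so that $pqw$ is a triangle of $\mathcal T$. The geodesics $vp$ and $vq$ cross fewer edges. Writing $\lambda=e^{D/2}$, Theorem \ref{t.strong}(1) and the inductive hypothesis give
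\[ \lambda_\Gamma(u_v,u_w)\lambda(p,q)\le\lambda(v,p)\lambda(w,q)+\lambda(v,q)\lambda(w,p). \]
By the Ptolemy relation for decorated ideal quadrilaterals \cite[\S2]{Pen}, the right side equals $\lambda(v,w)\lambda(p,q)$.
\end{proof}

In particular, the horoballs have disjoint interiors.

\begin{lem}\label{l.coarsemap}
There is a measurable map $f_u:H_u\to\Gamma$, defined almost everywhere and equal to $u_v$ on the horoball at $v$, such that
\[ d_\Gamma(f_u(x),f_u(y))\le d(x,y)+C_1. \]
The constant $C_1$ depends only on $\Gamma$. The construction is equivariant under $\Gamma$ and under the group $\PSL_2(\Z)$ of orientation-preserving automorphisms of $\mathcal T$.
\end{lem}

\begin{proof}
Suppose that $x$ lies in no horoball. Outside a null set, $x$ lies in a unique triangle and has a unique nearest side $vw$, which we orient so that the triangle is on its left. Write $D=D(v,w)$. The distance from $x$ to $vw$ is less than $1$, so $D\le b_v(x)+b_w(x)\le D+2$. Let $t=\min\{b_v(x),D\}$, and define
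\[ f_u(x)=u_v\,\sigma(u_v^{-1}u_w,t). \]
Since $b_v(x)$ and $b_w(x)$ are non-negative, we have $t\ge b_v(x)-2$ and $D-t\ge b_w(x)-2$. For any $a\in\Gamma$, Theorem \ref{t.strong} gives
\begin{align*}
d_\Gamma(f_u(x),a)+D&\le\max\{d_\Gamma(a,u_v)+d_\Gamma(f_u(x),u_w),\ d_\Gamma(a,u_w)+d_\Gamma(f_u(x),u_v)\}+2\\
&\le D+\max\{d_\Gamma(a,u_v)-b_v(x),\ d_\Gamma(a,u_w)-b_w(x)\}+C_0+4.
\end{align*}
Write $b_v^+=\max\{b_v,0\}$ and $C_2=C_0+4$. We have shown that
\begin{equation}\label{e.sup}
d_\Gamma(f_u(x),a)\le\sup_v\big(d_\Gamma(a,u_v)-b_v^+(x)\big)+C_2,
\end{equation}
and this is also clear when $x$ lies in a horoball.

By Lemma \ref{l.ptolemy}, $d_\Gamma(u_p,u_v)\le b_p^+(y)+b_v^+(y)$ for all $p$, $v$ and $y$. Applying \eqref{e.sup} at $y$ with $a=u_p$ gives $d_\Gamma(f_u(y),u_p)\le b_p^+(y)+C_2$. Applying it at $x$ with $a=f_u(y)$ now gives
\[ d_\Gamma(f_u(x),f_u(y))\le\sup_v\big(b_v^+(y)-b_v^+(x)\big)+2C_2\le d(x,y)+2C_2.\qedhere \]
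\end{proof}

Fix a smooth, non-negative, isometry-invariant kernel $\kappa(x,y)$ of integral one, which vanishes when $d(x,y)\ge1$. Let $F^u(x)$ be the image under $f_u$ of the probability measure $\kappa(x,y)\,dy$. Then $F^u:H_u\to P_r$ is $L$-Lipschitz, where $r$ and $L$ depend only on $\Gamma$. Its coordinates are smooth, and it is the point mass at $u_v$ on the set $\{b_v<-1\}$.

\subsection{The area identity}

\begin{lem}\label{l.area}
For each balanced law $m$, there is a $G$-invariant probability measure on $\Gamma\backslash(\MM(r,L)\times\Omega)$ such that
\[ \E\,\omega(F(x),F(y),F(z))=\tfrac{\tau(m)}\pi\Area(x,y,z)\qquad\text{for all }x,y,z\in\HH. \]
\end{lem}

\begin{proof}
We first construct a random pair $(u,\omega)$, defined up to the action of $\Gamma$. Choose $\omega$ and the labels of a base triangle $T_0$ according to $m$, and proceed outwards through the dual tree of $\mathcal T$. Suppose that an edge has labels $a,b$, and that the triangle on its left is already labelled. Choose the remaining label $c$ on its right so that $(b,a,c,\omega)$ has the conditional law of $m$ given $(b,a,\omega)$, independently of the earlier choices. Since $m$ is balanced, the law of $(u,\omega)$ is invariant under the rotation of $T_0$ and under the half-turn about one of its sides. These generate $\PSL_2(\Z)$.

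Consider the triples $(u,\omega,j)$, where $j:\HH\to H_u$ is an orientation-preserving isometry. Distribute $j$ according to Haar measure, normalized so that $j(o)$ is distributed by area. As $G$ is unimodular, the resulting infinite measure is invariant under the commuting actions of $\PSL_2(\Z)$ and $G$. The set $\{j(o)\in T_0\}$ has measure $\pi$, and is a union of three fundamental domains for $\PSL_2(\Z)$. The map $(u,\omega,j)\mapsto(F^u\circ j,\omega)$ is invariant under $\PSL_2(\Z)$ and equivariant under $G$. We push forward the normalized measure on $\{j(o)\in T_0\}$ by this map, and obtain a $G$-invariant probability measure.

For $F$ with smooth coordinates and $g\in\Gamma$, consider the $1$-form
\[ \alpha_g=\sum_{a,b}\omega(g,a,b)\,F_a\,dF_b. \]
The cocycle identity gives $\alpha_g-\alpha_h=d\big(\omega(g,h,F(\cdot))\big)$. It follows that
\[ \theta=d\alpha_g\qquad\text{and}\qquad\beta(x,y)=\int_{[x,y]}\alpha_g-\omega(g,F(x),F(y)) \]
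do not depend on $g$, so they are $\Gamma$-invariant functions of $(F,\omega)$. The form $\theta$ is uniformly bounded, and $\beta$ is antisymmetric and bounded in terms of $d(x,y)$. By Stokes' theorem, for a geodesic triangle $\Delta$ with vertices $x,y,z$,
\begin{equation}\label{e.stokes}
\int_\Delta\theta=\omega(F(x),F(y),F(z))+\beta(x,y)+\beta(y,z)+\beta(z,x).
\end{equation}
By $G$-invariance, $\E\theta$ is a constant $k$ times the area form. Some element of $G$ exchanges $x$ and $y$, so $\E\beta(x,y)=0$. Thus $\E\,\omega(F(x),F(y),F(z))=k\Area(x,y,z)$.

To find $k$, apply \eqref{e.stokes} to the ideal triangle $T_0\subset H_u$, with labels $a,b,c$. This is legitimate because $F^u$ is constant near each ideal vertex. The three terms $\beta$ are bounded, since only finitely many decorated triangles occur. Each has mean zero, since the law of $(u,\omega)$ is invariant under the half-turn about the corresponding side. By the definition of our measure,
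\[ \pi k=\E\int_{T_0}\theta=\E\,\omega(a,b,c)=\tau(m).\qedhere \]
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.max}]
Apply Lemma \ref{l.area} to the laws from Lemma \ref{l.balanced}. The resulting measures all live on one compact space $\Gamma\backslash(\MM\times\Omega)$, on which $\omega(F(x),F(y),F(z))$ is continuous. Any weak$^*$ limit is $G$-invariant and satisfies \eqref{e.max}.
\end{proof}

\section{Maximal planes are proper}\label{s.proper}

The following result, with Proposition \ref{p.max}, shows that (1) implies (2) in Theorem \ref{t.equiv}.

\begin{prop}\label{p.proper}
For a maximal measure, almost every $F$ is a proper map.
\end{prop}

The idea is to use $\omega$ to send each element of $\Gamma$ back to the plane. We identify $\partial\HH$ with $S^1=\R/\Z$. Let $\ori(\xi,\eta,\zeta)=\pm1$ be the orientation of a triple of distinct points, and let $[\xi,\eta]$ be the positively oriented arc from $\xi$ to $\eta$.

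\begin{lem}\label{l.circle}
Let $c\in L^\infty(S^1\times S^1)$ be antisymmetric, with $|c|\le1$ and
\[ c(\xi,\eta)+c(\eta,\zeta)+c(\zeta,\xi)=\ori(\xi,\eta,\zeta) \]
almost everywhere. Then there is a unique probability measure $\nu$ on $S^1$ such that $c(\xi,\eta)=1-2\nu([\xi,\eta])$ almost everywhere.
\end{lem}

\begin{proof}
The function $c_0(\xi,\eta)=1-2\operatorname{Leb}([\xi,\eta])$ satisfies the same identity. Hence $c-c_0$ is a cocycle, and so it equals $2h(\xi)-2h(\eta)$ for some $h\in L^\infty(S^1)$. Put $\Phi(t)=t+h(t)$ for $t\in\R$. Then $c(s,t)=1-2(\Phi(t)-\Phi(s))$ for almost every $s<t<s+1$. Since $c\le1$, the function $\Phi$ agrees almost everywhere with a non-decreasing function, and we take $\nu=d\Phi$. Uniqueness is clear.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.proper}]
Lift the maximal measure to a $\Gamma\times G$-invariant Radon measure $\mu$ on $\MM\times\Omega$. Fix a torsion-free cocompact lattice $\Pi<G$. For $\xi\in S^1$, let $\xi(t)$ be the geodesic ray from $o$ to $\xi$, and define
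\[ \bar F_n(\xi)=\frac1n\int_0^nF(\xi(t))\,dt,\qquad c_a^n(\xi,\eta)=\omega(a,\bar F_n(\xi),\bar F_n(\eta)) \]
for $a\in\Gamma$. Pass to a subsequence along which each $c_a^n$ has a weak$^*$ limit $c_a$ in $L^\infty(\MM\times\Omega\times S^1\times S^1)$.

The family $(c_a^n)$ is equivariant under $\Gamma$. Two rays with the same endpoint converge exponentially after a shift of time, and $F$ is Lipschitz. So replacing $o$ by another basepoint changes $\bar F_n(\xi)$ by $O(1/n)$ in $\ell^1(\Gamma)$, uniformly in $F$ and $\xi$. It follows that the limit $(c_a)$ is equivariant under $\Gamma\times\Pi$.

For distinct $\xi,\eta,\zeta$, the area of the triangle with vertices $\xi(t_1),\eta(t_2),\zeta(t_3)$ tends to $\pi\ori(\xi,\eta,\zeta)$ as $\min t_i\to\infty$. By \eqref{e.max}, the expectation of
\[ c_a^n(\xi,\eta)+c_a^n(\eta,\zeta)+c_a^n(\zeta,\xi)=\omega(\bar F_n(\xi),\bar F_n(\eta),\bar F_n(\zeta)) \]
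tends to $\ori(\xi,\eta,\zeta)$. The right side takes values in $[-1,1]$, so it converges in probability to this extreme value. Thus $c_a$ satisfies the hypotheses of Lemma \ref{l.circle} for $\mu$-almost every $(F,\omega)$. We obtain probability measures $\nu_a$ on $S^1$, which depend measurably and $\Gamma\times\Pi$-equivariantly on $(F,\omega,a)$.

Fix a strictly positive probability vector $w$ on $\Gamma$, and let $\bar\nu_a=\sum_bw(a^{-1}b)\nu_b$. The support $Z$ of $\bar\nu_a$ does not depend on $a$. The event that $Z$ has at most two points is invariant under $\Gamma\times\Pi$. If it had positive probability, then averaging the uniform measure on $Z$ over this event would give a $\Pi$-invariant probability measure on $S^1$, which is impossible. So, almost surely, $\bar\nu_a^{\otimes3}$ gives positive mass to the triples of distinct points.

Condition $\bar\nu_a^{\otimes3}$ on these triples, send each triple to the center of its ideal triangle, and record which translate of a fixed Borel fundamental domain for $\Pi$ contains the center. This gives probability vectors $p_a$ on $\Pi$, again depending equivariantly on $(F,\omega,a)$. For $g,h\in\Pi$, set
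\[ T(g,h)=\sum_aF_a(go)\,p_a(h). \]
This is a $\Gamma$-invariant function of $(F,\omega)$, and $\E T(g,h)=\E T(1,g^{-1}h)$. Therefore
\[ \E\sum_gT(g,h)=\E\sum_{h'}T(1,h')=1\qquad\text{for every }h. \]
Almost surely, all the sums $\sum_gT(g,h)$ are finite. Given $a$, choose $h$ with $p_a(h)>0$. We conclude that $\sum_gF_a(go)<\infty$ for every $a\in\Gamma$. Hence, for each finite subset of $\Gamma$, only finitely many of the measures $F(go)$ are supported in it. Since $\Pi o$ is coarsely dense in $\HH$, it follows from \eqref{e.coarse} that $F$ is proper.
\end{proof}

\section{Almost closed surfaces}\label{s.surfaces}

\subsection{Cutting a proper plane}

We prove that (2) implies (3) in Theorem \ref{t.equiv}. Fix a proper invariant random plane on $\Gamma\backslash\MM(r,L)$, and let $A$ be as in \eqref{e.coarse}. Fix $h>0$ so that balls of radius $s$ in $\Gamma$ have at most $e^{hs}$ elements.

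For $M>0$, we say that $x\in\HH$ is \emph{$M$-light} if the set $\{y:d_F(x,y)\le2r+2A\}$ has area at most $M$. By properness, the probability that a given point is $M$-light tends to $1$ as $M\to\infty$. The next estimate says that shortcuts are rare enough to be avoided by any Fuchsian group of critical exponent less than one.

\begin{lem}\label{l.short}
For all $x\in\HH$ and $s\geq0$,
\[ \mathbb P\big(x\text{ is $M$-light and }d_F(o,x)\le s\big)\le Me^{hs-d(o,x)}. \]
\end{lem}

\begin{proof}
Fix $F$, and let $W$ be the set of $M$-light points $y$ with $d_F(o,y)\le s$. For $a\in\Gamma$, let $W_a=\{y\in W:F_a(y)>0\}$. At most $e^{hs}$ of these sets are non-empty. If $y_0\in W_a$, then every point $y$ of the $1$-neighborhood of $W_a$ satisfies $d_F(y_0,y)\le2r+2A$. So the $1$-neighborhood of $W$ has area at most $Me^{hs}$.

Let $t=d(o,x)$, and suppose that $W$ contains a proportion $p$ of the circle of radius $t$ about $o$. Then the same neighborhood has area at least $2\pi p(\cosh(t+1)-\cosh t)\ge pe^t$. Thus $p\le Me^{hs-t}$. By invariance under rotations about $o$, the probability in the statement equals $\E p$.
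\end{proof}

\begin{prop}\label{p.cut}
If $\Gamma$ has a proper invariant random plane, then it contains almost closed quasiconvex surfaces.
\end{prop}

\begin{proof}
Fix $\epsilon>0$. We restrict the plane to a free Fuchsian group, approximate it by a finite object, and then discard the places where there are shortcuts.

\emph{The model surface.} Cut a closed hyperbolic surface of genus two along a non-separating simple geodesic, of length $\ell_0$ say, and glue $k$ copies of the result in a chain. We obtain a surface $S_0$ with $\chi(S_0)=-2k$ and two boundary geodesics of length $\ell_0$. Choose $k$ so that
\begin{equation}\label{e.k}
2(A\ell_0+1)+1\le\epsilon(2k-1).
\end{equation}
The surface $S_0$ is the thickening of a ribbon graph $Y_0$ with one vertex and $n=2k+1$ edges. The edges give a free basis of $\Lambda=\pi_1S_0<G$, in which the boundary components are cyclically reduced words $w_1,w_2$. We denote the lengths of these words by $n_1,n_2$. The group $\Lambda$ is convex cocompact, and its critical exponent $\delta_0$ is less than $1$ \cite{Bea}.

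There is $B\geq1$ such that, if $\lambda\in\Lambda$ is represented by a subword of $w_j^\infty$ with $m$ letters, then
\begin{equation}\label{e.B}
A(d(o,\lambda o)+1)\le A\ell_0m/n_j+B.
\end{equation}
Let $\vartheta=1/(12nB)$.

\emph{Clean vertices.} Choose $M$ so that $o$ is $M$-light with probability at least $1-\vartheta$. Let $\kappa_0=(1-\delta_0)/2h$. We call $\lambda\in\Lambda$ \emph{clean} if $\lambda o$ is $M$-light and
\[ d_F(\lambda o,\lambda'o)\ge\kappa_0\,d(\lambda o,\lambda'o)-T \]
for every $\lambda'\in\Lambda$ such that $\lambda'o$ is $M$-light. By Lemma \ref{l.short}, the probability that the second condition fails is at most
\[ Me^{-hT}\sum_{\lambda'\in\Lambda}e^{-\frac{1+\delta_0}2d(o,\lambda'o)}. \]
The series converges. We choose $T$ so that each $\lambda$ is clean with probability at least $1-2\vartheta$.

Given $F$, choose $f(\lambda)\in\Gamma$ according to $F(\lambda o)$, independently for $\lambda\in\Lambda$. Then $|f(\lambda)^{-1}f(\lambda')|$ lies between $d_F(\lambda o,\lambda'o)-2r$ and $d_F(\lambda o,\lambda'o)$. The orbit map of $\Lambda$ is a quasi-isometric embedding. Hence there is $Q$ such that $f$ sends every reduced path through clean vertices, in the Cayley tree of $\Lambda$, to a $(Q,Q)$-quasi-geodesic. Let $R\ge B\max\{n_1,n_2\}$ be an integer large enough for the local-to-global principle with this $Q$.

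\emph{A finite model.} Mark each $\lambda\in\Lambda$ with the increments $f(\lambda)^{-1}f(\lambda s)$, where $s$ ranges over the basis and its inverses, and with a symbol recording whether $\lambda$ is clean. This is a $\Lambda$-stationary process with finitely many values. We approximate it as in \cite[\S2]{Bo2}.

A \emph{pattern} is a marking of the $R$-ball in $\Lambda$ which occurs with positive probability. Let $W(p)$ be the probability of the pattern $p$. For a basis element $s$, let $W_s(p,q)$ be the probability of seeing $p$ around $1$ and $q$ around $s$. Then
\[ \sum_pW(p)=1,\qquad\sum_qW_s(p,q)=\sum_qW_s(q,p)=W(p). \]
These equations have integer coefficients, so there are arbitrarily nearby non-negative rational solutions with the same zero entries. Take one in which the patterns with unclean center have total weight at most $3\vartheta$, and let $N$ be a common denominator.

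Take $NW(p)$ vertices of type $p$. For each $s$, choose a permutation of all the vertices which sends exactly $NW_s(p,q)$ vertices of type $p$ to vertices of type $q$. These permutations define a possibly disconnected cover $Y\to Y_0$ of degree $N$. Mark each vertex by the central mark of its type. Adjacent patterns agree on their overlap, so the marks along the reduced paths of length at most $R$ from a vertex of type $p$ are those prescribed by $p$. The increments label the oriented edges of $Y$ by elements of $\Gamma$, and thus define a homomorphism to $\Gamma$ from the fundamental group of each component.

Delete the unclean vertices and the edges meeting them, and let $Y'$ be the remaining ribbon graph. The labels along any reduced path in $Y'$ trace out a path whose subpaths of length $R$ are $(Q,Q)$-quasi-geodesics. So the fundamental group of each component of $Y'$ embeds quasi-isometrically in $\Gamma$. It is free, so the homomorphism is injective.

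\emph{Euler characteristic and boundary.} We deleted at most $6n\vartheta N\le N$ edges. Therefore
\[ -\chi(Y')\ge(n-2)N=(2k-1)N. \]
Consider a segment with $m$ edges of a boundary cycle of $Y$ covering $w_j$. Divide it into pieces of at most $R$ edges, and apply \eqref{e.coarse} and \eqref{e.B} to each piece. The product of its labels has word length at most
\[ A\ell_0m/n_j+B(m/R+1)\le(A\ell_0+1)m/n_j+B. \]
For a whole boundary cycle, we apply this to its powers and find that its stable length is at most $(A\ell_0+1)m/n_j$.

The boundary cycles covering $w_j$ have $Nn_j$ edges in total. Each edge occurs twice in the boundary, so the deleted edges cut the cycles that they meet into at most $12n\vartheta N=N/B$ segments. Every boundary cycle of $Y'$ is either an uncut cycle or a concatenation of these segments, and each segment is used once. Hence the total stable length of the boundary of $Y'$ is at most $2N(A\ell_0+1)+N$. By \eqref{e.k}, this is at most $-\epsilon\chi(Y')$. It follows that some component of $Y'$ thickens to a surface $S$ with $\chi(S)<0$ and $\ell(\partial S)\le\epsilon|\chi(S)|$.
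\end{proof}

\subsection{The converse}

Clearly (3) implies (4). The next result shows that (4) implies (1), and completes the proof of Theorem \ref{t.equiv}.

\begin{prop}
Suppose that Lemma \ref{l.alt}(b) holds with constant $C$. Let $S$ be a compact connected oriented surface with $\partial S\ne\emptyset$ and $\chi(S)<0$. If $\pi_1S\to\Gamma$ is injective, then $2|\chi(S)|\le(2C+1)\,\ell(\partial S)$.
\end{prop}

\begin{proof}
Regard $H=\pi_1S$ as a subgroup of $\Gamma$. Let it act on $\HH$ through a hyperbolic structure on $S$ with geodesic boundary, and choose an $H$-equivariant map $q:\Gamma\to\HH$. The function $c(a,b,b')=\Area(qa,qb,qb')$ is an $H$-invariant cocycle bounded by $\pi$. Bounded $H$-invariant real cochains are the same as equivariant cochains with values in $\ell^\infty(\Gamma/H)$. So by Lemma \ref{l.alt}, the restriction of $c$ to $P$ has an $H$-invariant primitive $\eta$ with $|\eta|\le2\pi C$.

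The surface $H\backslash\HH$ is non-compact, so the area form has an $H$-invariant primitive $\alpha$. The cochain $\eta_0(a,b)=\int_{[qa,qb]}\alpha$ is a second $H$-invariant primitive of $c$. Since $P$ is simply connected, summing $\eta-\eta_0$ along an edge path from $1$ to $\gamma\in H$ defines a homomorphism $\psi:H\to\R$. Using a word geodesic $1=a_0,\dots,a_m=\gamma$, we find
\[ |\psi(\gamma)+\eta_0(1,\gamma)|=\Big|\sum_i\eta(a_i,a_{i+1})-\sum_ic(1,a_i,a_{i+1})\Big|\le(2C+1)\pi|\gamma|. \]
Let $\gamma$ represent an oriented boundary geodesic $\partial_jS$. By Stokes' theorem, $\eta_0(1,\gamma^n)$ differs from $n\int_{\partial_jS}\alpha$ by at most $2\pi$. Applying the inequality to $\gamma^n$ and letting $n\to\infty$ gives
\[ \Big|\psi(\gamma)+\int_{\partial_jS}\alpha\Big|\le(2C+1)\pi\,\ell(\gamma). \]
Now sum over the boundary components. The values of $\psi$ sum to zero, and the integrals sum to the area of $S$, which is $2\pi|\chi(S)|$.
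\end{proof}

\section{Unitary coefficients and applications}\label{s.applications}

\subsection{Gaussian cocycles}

We turn a Hilbert space valued cocycle into a Gaussian random cocycle. This is unbounded, but it becomes bounded after division by a slowly varying weight.

\begin{proof}[Proof of Theorem \ref{t.main}]
By Theorem \ref{t.equiv} and Lemma \ref{l.alt}, it suffices to assume Lemma \ref{l.alt}(b), with constant $C$, and show that every cocycle $c\in C^2(P;\mathcal H)$ is a coboundary. We regard $\mathcal H$ as a real Hilbert space, and we may assume that it is separable. The Gaussian construction \cite[\S A.7]{BHV} gives a measure preserving action of $\Gamma$ on a probability space $Y$, and an equivariant isometric embedding $\mathcal H\subset L^2(Y)$ whose image consists of Gaussian random variables.

Let $m(y)$ be the maximum of $|c(\sigma)(y)|$ over the finitely many $2$-simplices $\sigma$ containing $1$. Then $m\in L^p(Y)$ for all finite $p$. Let $\epsilon=1/(12Cr_0)$, and define
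\[ \phi(y)=1+\sup_{g\in\Gamma}e^{-\epsilon|g|}m(gy). \]
For large $p$, the function $\sum_ge^{-p\epsilon|g|}m(gy)^p$ is integrable. So $\phi\in L^2(Y)$. We also have $\phi(gy)\le e^{\epsilon|g|}\phi(y)$.

For a simplex $\sigma$ of $P$, let $\phi_\sigma(y)=\max_{a\in\sigma}\phi(a^{-1}y)$. If $\sigma'$ is a face of $\sigma$, then
\begin{equation}\label{e.weight}
0\le1-\phi_{\sigma'}/\phi_\sigma\le\epsilon r_0.
\end{equation}
For a cochain $b$ with values in the measurable functions on $Y$, write $b/\phi$ for the cochain $\sigma\mapsto b(\sigma)/\phi_\sigma$, and let $\|b\|_\phi$ be its norm in $L^\infty(Y)$. Then $\|c\|_\phi\le1$.

Let $b$ be any $2$-cocycle with $\|b\|_\phi\le1$. By \eqref{e.weight}, we have $\|\delta(b/\phi)\|\le4\epsilon r_0\le1/C$. We apply Lemma \ref{l.alt}(b) to the module $L^\infty(Y)$, and obtain $\eta'$ with $\|\eta'\|\le C$ and $\|b/\phi-\delta\eta'\|\le1/2$. Put $\eta(\sigma)=\phi_\sigma\eta'(\sigma)$. Using \eqref{e.weight} again,
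\[ \|\eta\|_\phi\le C,\qquad\|b-\delta\eta\|_\phi\le\tfrac12+3C\epsilon r_0=\tfrac34. \]
Iterating, we find a primitive $\eta$ of $c$ with $\|\eta\|_\phi\le4C$. It takes values in $L^2(Y)$. Its orthogonal projection to $\mathcal H$ is a primitive of $c$ in $C^1(P;\mathcal H)$.
\end{proof}

\subsection{$\CAT(-1)$ spaces}

\begin{proof}[Proof of Theorem \ref{t.cat}]
The space $X$ is aspherical, and $\Gamma=\pi_1X$ is an infinite hyperbolic group. We check the hypothesis of Theorem \ref{t.main}. By Shapiro's lemma and induction of representations, it suffices to do this for a subgroup of finite index. This settles case (1), and case (3) in dimension two. In case (2), the $\ell^2$-Betti numbers satisfy $b_2^{(2)}-b_1^{(2)}=\chi(X)>0$, so $H^2(\Gamma;\ell^2\Gamma)\ne0$.

In case (3), we may assume that $X$ is oriented, and we fix a smooth Riemannian metric on it. Hyperbolic groups satisfy the strong Novikov conjecture \cite{CM}. We use the following theorem from \cite[Corollary 4]{Lott}. For a closed oriented aspherical $n$-manifold whose fundamental group satisfies this conjecture, zero lies in the spectrum of the Laplacian on square-integrable $k$-forms on the universal cover, where $k=n/2$ for even $n$ and $k=(n\pm1)/2$ for odd $n$. For $n=3,4,5$, this applies with $k=2$.

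By \cite{GS}, zero is also in the spectrum of the combinatorial Laplacian on $C^2(X;\ell^2\Gamma)$, for a triangulation of $X$. So there are cochains $c_i$ of norm one with $\delta c_i\to0$ and $\delta^*c_i\to0$. Let $\mathcal H$ be an ultrapower of $\ell^2\Gamma$, which is a unitary representation. The $c_i$ define a non-zero $c\in C^2(X;\mathcal H)$ with $\delta c=0$ and $\delta^*c=0$. This cocycle is orthogonal to the coboundaries, so $H^2(\Gamma;\mathcal H)\ne0$.

It remains to transfer the conclusions of Theorem \ref{t.main} to $X$. Fix a point $\tilde x$ in the universal cover $\tilde X$, and send $p\in P_r$ to the barycenter of $\sum_ap_a\delta_{a\tilde x}$. This map is equivariant and proper. It is uniformly locally Lipschitz, because the barycenter is $1$-Lipschitz for the Wasserstein metric \cite{Stu}. Composing with it gives a proper invariant random plane in $X$. Finally, quasi-isometrically embedded subgroups of $\Gamma$ are convex cocompact, and $\ell(\gamma)$ is uniformly comparable to the length of the closed geodesic representing $\gamma$.
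\end{proof}

The proof uses the curvature assumption only in its first sentence and its last paragraph. Thus the conditions of Theorem \ref{t.equiv} hold whenever $\Gamma$ is an infinite hyperbolic group with a compact classifying space as in Theorem \ref{t.cat}. Condition (4) passes to overgroups, so they also hold for any hyperbolic group containing such a subgroup, whether or not the subgroup is quasiconvex.

\begin{proof}[Proof of Corollary \ref{c.meas}]
Realize $\Pi$ as a cocompact lattice in $G$, and take a proper invariant random plane. Given $F$, choose $f_0(g)\in\Gamma$ according to $F(go)$, independently for $g\in\Pi$. Let $f(g)=f_0(1)^{-1}f_0(g)$. The law of $f$ has the required invariance because the plane is $\Pi$-invariant. The map $f$ is uniformly Lipschitz by \eqref{e.coarse}, and it is finite-to-one because $F$ is proper.
\end{proof}

\begin{thebibliography}{BHM11}

\bibitem[BS23]{BS} U. Bader and R. Sauer, \emph{Higher Kazhdan property and unitary cohomology of arithmetic groups}, arXiv:2308.06517.

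\bibitem[Bea71]{Bea} A. F. Beardon, \emph{Inequalities for certain Fuchsian groups}, Acta Math. 127 (1971).

\bibitem[BHV08]{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's property (T)}, Cambridge University Press, 2008.

\bibitem[BHM11]{BHM} S. Blach\`ere, P. Ha\"issinsky and P. Mathieu, \emph{Harmonic measures versus quasiconformal measures for hyperbolic groups}, Ann. Sci. \'Ec. Norm. Sup\'er. 44 (2011).

\bibitem[BK05]{BK} M. Bonk and B. Kleiner, \emph{Quasi-hyperbolic planes in hyperbolic groups}, Proc. Amer. Math. Soc. 133 (2005).

\bibitem[Bow04]{Bo1} L. Bowen, \emph{Weak forms of the Ehrenpreis conjecture and the surface subgroup conjecture}, arXiv:math/0411662.

\bibitem[Bow09]{Bo2} L. Bowen, \emph{Free groups in lattices}, Geom. Topol. 13 (2009).

\bibitem[BIW10]{BIW} M. Burger, A. Iozzi and A. Wienhard, \emph{Surface group representations with maximal Toledo invariant}, Ann. of Math. 172 (2010).

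\bibitem[Cal08]{Cal} D. Calegari, \emph{Surface subgroups from homology}, Geom. Topol. 12 (2008).

\bibitem[CW15]{CW} D. Calegari and A. Walker, \emph{Random groups contain surface subgroups}, J. Amer. Math. Soc. 28 (2015).

\bibitem[CM90]{CM} A. Connes and H. Moscovici, \emph{Cyclic cohomology, the Novikov conjecture and hyperbolic groups}, Topology 29 (1990).

\bibitem[CLT20]{CLT} D. Constantine, J.-F. Lafont and D. J. Thompson, \emph{Strong symbolic dynamics for geodesic flows on CAT(-1) spaces and other metric Anosov flows}, J. \'Ec. polytech. Math. 7 (2020).

\bibitem[CDP90]{CDP} M. Coornaert, T. Delzant and A. Papadopoulos, \emph{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441, Springer, 1990.

\bibitem[GL09]{GL} D. Gaboriau and R. Lyons, \emph{A measurable-group-theoretic solution to von Neumann's problem}, Invent. Math. 177 (2009).

\bibitem[GS91]{GS} M. Gromov and M. Shubin, \emph{Von Neumann spectra near zero}, Geom. Funct. Anal. 1 (1991).

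\bibitem[Ham15]{Ham} U. Hamenst\"adt, \emph{Incompressible surfaces in rank one locally symmetric spaces}, Geom. Funct. Anal. 25 (2015).

\bibitem[KLM24]{KLM} J. Kahn, F. Labourie and S. Mozes, \emph{Surface groups in uniform lattices of some semi-simple groups}, Acta Math. 232 (2024).

\bibitem[KM08]{KM2} J. Kahn and V. Markovic, \emph{The Weil--Petersson distance between finite degree covers of punctured Riemann surfaces and random ideal triangulations}, arXiv:0806.2304.

\bibitem[KM12]{KM} J. Kahn and V. Markovic, \emph{Immersing almost geodesic surfaces in a closed hyperbolic three manifold}, Ann. of Math. 175 (2012).

\bibitem[KR]{KR} J. Kahn and Z. Rao, \emph{Surface subgroups for cocompact lattices of isometries of $\mathbb H^{2n}$}.

\bibitem[Lot96]{Lott} J. Lott, \emph{The zero-in-the-spectrum question}, Enseign. Math. 42 (1996).

\bibitem[Min01]{Min} I. Mineyev, \emph{Straightening and bounded cohomology of hyperbolic groups}, Geom. Funct. Anal. 11 (2001).

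\bibitem[Mon06]{Mon} N. Monod, \emph{An invitation to bounded cohomology}, Proceedings of the International Congress of Mathematicians, Vol. II, 2006.

\bibitem[N\v S16]{NS} B. Nica and J. \v Spakula, \emph{Strong hyperbolicity}, Groups Geom. Dyn. 10 (2016).

\bibitem[Pen87]{Pen} R. C. Penner, \emph{The decorated Teichm\"uller space of punctured surfaces}, Comm. Math. Phys. 113 (1987).

\bibitem[Sav21]{Sav} A. Savini, \emph{Algebraic hull of maximal measurable cocycles of surface groups into Hermitian Lie groups}, Geom. Dedicata 213 (2021).

\bibitem[Stu03]{Stu} K.-T. Sturm, \emph{Probability measures on metric spaces of nonpositive curvature}, Contemp. Math. 338 (2003).

\bibitem[Wil18]{Wil} H. Wilton, \emph{Essential surfaces in graph pairs}, J. Amer. Math. Soc. 31 (2018).

\end{thebibliography}

\end{document}
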